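# Extremals for critical Adams–Moser–Trudinger inequalities of every order, on ℝⁿ and on graded groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sharp Adams inequality in $W_0^{m,n/m}(\Omega)$ has an extremal function for all $1\le m<n$ and every bounded Lipschitz domain. We prove the same for the sharp Moser–Trudinger inequality on the Heisenberg group and on every Carnot group, and for fractional powers of positive Rockland operators on graded groups. The whole-space inequalities also have extremals when the Sobolev exponent is not $2$. The proof uses no symmetrization, no classification of bubbles and no formula for the concentration level.

## 1. Introduction

### Known results

Let $\nabla^m$ denote $\Delta^{m/2}$ for even $m$ and $\nabla\Delta^{(m-1)/2}$ for odd $m$. For bounded $\Omega\subset\mathbb R^n$, Moser [Mo] ($m=1$) and Adams [A] ($m<n$) found the largest $\alpha$ for which
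$$\sup\Big\{\int_\Omega e^{\alpha|u|^{n/(n-m)}}:\ u\in W_0^{m,n/m}(\Omega),\ \|\nabla^mu\|_{n/m}\le1\Big\}<\infty .$$
Sharp analogues are known on the Heisenberg group [CoL, LL], on Carnot groups [BMT], and for fractional and more general operators [Ma, FM, SS]. Ruzhansky and Yessirkegenov [RY] proved a Trudinger inequality on every graded group. They expressed its best exponent through Gagliardo–Nirenberg constants and showed that those constants are attained.

At the sharp exponent the exponential functional is not weakly continuous. Attainment has been established in the following cases.

* **First order, Euclidean.** Carleson and Chang [CC] treated balls, and Flucher [Fl] and Lin [Li] treated general domains. Ruf [R] and Li–Ruf [LR] treated $\mathbb R^n$; see also Ishiwata [I].
* **Higher order, $n=2m$.** Lu and Yang [LY] treated $n=4$, and DelaTorre and Mancini [DM] all even $n$. For $\mathbb R^4$ see [CLZ].
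* **Second order with Navier conditions**, on balls of large dimension [dOM].
* **Fractional order**, for $n=1$ and Sobolev exponent $2$ [MM].

Recent accounts are in [MOR, WZ]. On the Heisenberg group, [KLMS] obtains maximizers for problems with a singular weight in subcritical regimes. To my knowledge, attainment was open for the inequality displayed above whenever $m\ge2$ and $n\neq2m$, and for the critical inequality on every non-abelian Carnot group.

### Setting and main theorem

Let $G$ be a graded group with dilations $\delta_\lambda$ of positive integer weights and homogeneous dimension $Q$. Fix a homogeneous norm satisfying the triangle inequality [HS]. Functions are real-valued. Let
$$0<s<Q,\qquad p=Q/s,\qquad q=p/(p-1).$$
We consider two types of operator $A$.

**(R)** $A=\mathcal R^{s/\nu}$, where $\mathcal R$ is a positive Rockland operator of degree $\nu$ with real coefficients.

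**(D)** $A$ is a finite vector of left-invariant differential operators, homogeneous of degree $s$. We require a kernel $K_0$, smooth off $0$ and homogeneous of degree $s-Q$, with
$$u(x)=\int K_0(x^{-1}y)\cdot Au(y)\,dy\qquad(u\in C_c^\infty(G)).\tag{1}$$

In case (R), formula (1) holds with the Riesz kernel. Moreover $A$ is symmetric, left-invariant, homogeneous of degree $s$, and continuous from $C_c^\infty$ to every $L^r$, $1<r<\infty$ [FR, §4.3]. We use nothing else about Rockland operators. In this case put
$$\alpha_A=Q\Big/\int_{1<|y|<e}|K_0|^q .$$

In case (D) put $\alpha_A=Q\,I_A^{q-1}$, where
$$I_A=\inf\Big\{\int_{1<|y|<e}|A\Gamma|^p:\ \Gamma\in C^\infty(G\setminus0),\ \Gamma\circ\delta_\lambda=\Gamma-\log\lambda\ \text{ for all }\lambda>0\Big\}.\tag{2}$$
By uniform convexity, $A\Gamma$ converges along minimizing sequences to a unique field $a_0$, homogeneous of degree $-s$. Call $A$ *nondegenerate* if $|y|^s|a_0(y)|$ lies between two positive constants.

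Call $A$ **admissible** if it is of type (R), or of type (D) with $p>4/3$, or of type (D) and nondegenerate.

For a nonempty bounded open set $\Omega$ we assume that, for some $c,C>0$,
$$|B(z,\varrho)\setminus\Omega|\ge c\varrho^{C}\qquad(z\in\partial\Omega,\ 0<\varrho<1).\tag{H}$$
Every domain that is Lipschitz, or merely Hölder, in exponential coordinates satisfies (H).

**Theorem.** *Let $A$ be admissible.*

*(a) Let $\Omega$ satisfy (H), and let $X$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|Au\|_p$. Then*
$$\sup_{u\in X,\ \|Au\|_p\le1}\int_\Omega e^{\alpha|u|^q}$$
*is finite exactly when $\alpha\le\alpha_A$. For $\alpha=\alpha_A$ it is attained, and every maximizing sequence has a subsequence converging in $X$.*

*(b) Let $\omega>0$, and let $X$ be the completion of $C_c^\infty(G)$ in the norm $\|u\|=(\|Au\|_p^p+\omega\|u\|_p^p)^{1/p}$. For $\alpha>0$,*
$$\sup_{u\in X,\ \|u\|\le1}\int_G\ \sum_{j\ge p-1}\frac{(\alpha|u|^q)^j}{j!}$$
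*is finite exactly when $\alpha\le\alpha_A$. For $\alpha=\alpha_A$ and $p\ne2$ it is attained, and maximizing sequences are precompact up to left translations. For $p=2$ the same holds provided the supremum exceeds $\alpha_A/\omega$.*

The new assertions are attainment and compactness. The sharp exponents are known in the classical cases, and we rederive them along the way.

**Corollary.** *The critical inequality has an extremal on every bounded Lipschitz domain, and on the whole group if $s\neq Q/2$, for each of the following operators:*

1. *$\nabla^m$, the full derivative tensor $D^m$, and $(-\Delta)^{s/2}$ on $\mathbb R^n$, for all $1\le m<n$ and $0<s<n$;*
2. *the horizontal gradient on any Carnot group with $Q\ge3$, in particular on every Heisenberg group;*
3. *every operator $\mathcal R^{s/\nu}$ of type (R) on any graded group.*

*Proof.* For $\nabla^m$, formula (1) is in [A], and it implies (1) for $D^m$. Both operators satisfy $|A(\Gamma\circ O)|=|A\Gamma|\circ O$ for orthogonal $O$. Uniqueness of $a_0$ gives $|a_0|=c|y|^{-m}$, and $c>0$ because $I_A>0$ (see §2).

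For the horizontal gradient $p=Q>4/3$. Formula (1) holds with $K_0$ the horizontal gradient of Folland's fundamental solution [Fo]. The remaining operators are of type (R). ∎

### Method

Since [CC], the usual strategy has been to compute the largest value that concentrating sequences can reach and to exceed it with an explicit test function. In our generality neither this value nor the limiting bubble is available.

We use the maximizing sequence itself as the test function. If it concentrates, we extract a probability density from it and dilate that density up to volume about $e^{-7N}$. The main estimate, Proposition 7, shows that this costs $O(N^{-\eta})$. The region outside the bubble then contributes at least $cN^{-\ell/(p-1)}$, where $\ell=1$ in (a) and $\ell=\lceil p-1\rceil$ in (b). Since $\eta>\ell/(p-1)$, this is a contradiction.

The gain from the outer region is familiar from the test functions of [LR, LY]. The entropy duality goes back to [B, CaL], and is used for the one-dimensional Moser problem in [LS]. The decay estimate in §4 is a form of Widman's hole-filling argument.

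## 2. Preliminaries

### Normalization and notation

Multiplying $A$ by a constant, we assume $\alpha_A=1$. The norm $\|Au\|_p$ is dilation invariant, so we may also arrange the following.

* In (a), $\overline\Omega$ lies in an open set $\Omega'$ of diameter less than the radius $R_1$ defined below. Put $\varepsilon=0$ and $\ell=1$.
* In (b), $\omega=1$. Put $\Omega=\Omega'=G$, $\varepsilon=1$ and $\ell=\lceil p-1\rceil$.

In both cases write
$$\|u\|^p=\|Au\|_p^p+\varepsilon\|u\|_p^p,\qquad \Phi(t)=\sum_{j\ge\ell}\frac{t^j}{j!},\qquad \mathsf S=\sup_{\|u\|\le1}\int\Phi(|u|^q).$$

Let $B_t$ be the ball about $0$ of **volume** $e^{-t}$. Its radius is $R_t=R_0e^{-t/Q}$. Put $S_j=B_j\setminus B_{j+1}$ and $D_t=\delta_{e^{t/Q}}$, so that $D_tB_t=B_0$. Write
$$f^x(y)=f(x^{-1}y),\qquad \rho*f=\int\rho(x)f^x\,dx,$$
and for a probability density $\rho$ write $\rho_t=e^t\rho\circ D_t$.

Fix $\chi\in C_c^\infty(B_0)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B_1}$. Fix a smooth probability density $\varphi$ supported in the interior of $S_0$. Put
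$$\chi_j=\chi\circ D_j,\qquad c_j(w)=\int\varphi_jw,\qquad W(w)=\sup_{i\in\mathbb Z}\|Aw\|_{L^p(S_i)}.$$
In (a) we have $c_0(u(x\,\cdot))=0$ for $u\in X$ and $x\in\Omega'$. In case (D) define
$$T_jw=A\big(\chi_j(w-c_j(w))\big)-\chi_jAw,$$
which is supported in $S_j$.

### Poincaré estimates

Smoothness and homogeneity give
$$|K_0(x^{-1}z)-K_0(z)|\le C|x||z|^{s-Q-1}\qquad(|z|\ge2|x|).\tag{3}$$
For $y\in B_0$ and $f\ge0$ define
$$Pf(y)=\int_{|z|<3R_0}|y^{-1}z|^{\min(s,1)-Q}f(z)\,dz+\int_{|z|\ge3R_0}|z|^{s-Q-1}f(z)\,dz.$$
Put $[f]_{r,i}=e^{i/r-i/p}\|f\|_{L^r(S_i)}$ and $\gamma=\min(1,Q-s)/Q$.

**Lemma 1.** *Let $w\in C_c^\infty(G)$.*

*(i) On $B_0$ we have $|w-c_0(w)|\le CP|Aw|$. In case (D) the same bound holds for $|T_0w|$, and for $|Yw|$ whenever $Y$ is a homogeneous left-invariant differential operator of degree in $[1,s-1]$.*

*(ii) For $1\le r<\infty$, $\ \|Pf\|_{L^r(S_0\cup S_1)}\le C\sum_ie^{-\gamma|i|}[f]_{r,i}$.*

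*(iii) $\|w-c_j(w)\|_{L^p(B_j)}\le Ce^{-j/p}W(w)$. In case (D), $\|T_jw\|_p\le C\sum_ie^{-\gamma|i-j|}\|Aw\|_{L^p(S_i)}$.*

*Proof.* For (i), subtract from (1) its $\varphi$-average and use (3). For $Yw$, differentiate (1); the differentiated kernels are still locally integrable. Leibniz's rule then bounds $T_0w$.

For (ii), use Young's inequality on the finitely many shells near $S_0\cup S_1$. Any other inner shell contributes at most $C\|f\|_{L^1(S_i)}\le Ce^{-i/q}[f]_{r,i}$. Any other outer shell contributes at most $Ce^{i/Q}[f]_{r,i}$.

Scaling now gives the bound on $T_jw$, together with
$$e^{j/p}\|w-c_j(w)\|_{L^p(S_j)}+|c_{j+1}(w)-c_j(w)|\le CW(w).$$
Summing over the shells of $B_j$ finishes (iii). ∎

Let $\Pi_tu(x)=\int\varphi_t(y)u(xy)\,dy$. By (3), $K_0-\varphi*K_0$ lies in a Lebesgue space of exponent slightly below $q$. Young's inequality and scaling give a finite $p_1$ with
$$\|u-\Pi_tu\|_{p_1}\le Ce^{-t/p_1}\|Au\|_p.\tag{4}$$
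In (a), $\Pi_0u=0$ on $\Omega$, so $\|u\|_{p_1}\le C\|u\|$. Thus in both cases $X$ is a uniformly convex space of functions, and Lemma 1 extends to it by density. For fixed $t$, the functions $\Pi_tu$ with $\|u\|\le1$ are locally bounded and equicontinuous. By (4), $X$ therefore embeds compactly in $L^1_{loc}$.

### The optimal kernel

In case (R) put $K=K_0$. In case (D) we construct $K$ from (2).

For $j<l$ put
$$w^{j,l}=\chi_j(w-c_j(w))-\chi_l(w-c_l(w)).$$
This function is supported in $B_j$ and equals $c_l(w)-c_j(w)$ on $B_{l+1}$. Also
$$Aw^{j,l}=(\chi_j-\chi_l)Aw+T_jw-T_lw.\tag{5}$$

Suppose $\Psi\in C^\infty(G\setminus0)$ satisfies $\Psi\circ\delta_\lambda=\Psi-c\log\lambda$. Applying Lemma 1 to $\Psi^{-i,i}$ and letting $i\to\infty$ shows that the lemma holds for $\Psi$. In particular $I_A>0$. It also follows that a minimizing sequence for (2), normalized by $c_0=0$, converges in $L^p_{loc}(G\setminus0)$ together with its derivatives of degree less than $s$.

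Let $\Gamma$ be $Q$ times its limit, and put
$$a=A\Gamma=Qa_0,\qquad K=|a|^{p-2}a=|a_0|^{p-2}a_0/I_A .$$
The last equality uses $\alpha_A=1$. Then $\Gamma\circ D_t=\Gamma-t$, and Lemma 1 holds on $X+\mathbb R\Gamma$. If $\overline{B_j}\subset\Omega$, then $w^{j,l}\in X$ for all $w\in X+\mathbb R\Gamma$.

The Euler equation of (2) says that $\int_{1<|y|<e}K\cdot A\Psi=c$ for every $\Psi$ as above. Given $\psi\in C_c^\infty(G)$, take
$$\Psi(y)=\int_0^\infty\big(\psi(\delta_\lambda y)-\psi(0)1_{\lambda<1}\big)\frac{d\lambda}\lambda,$$
for which $c=\psi(0)$. Fubini's theorem and homogeneity give $\int_G K\cdot A\psi=\psi(0)$. By approximation,
$$\int K\cdot Aw^{j,l}=c_l(w)-c_j(w)\qquad(w\in X+\mathbb R\Gamma).\tag{6}$$

In both cases $K$ is homogeneous of degree $s-Q$, and
$$\int_{B_t\setminus B_{t'}}|K|^q=t'-t\quad(t<t'),\qquad \int_E|K|\le C|E|^{1/p}.\tag{7}$$
The second bound holds because $|\{|K|>\lambda\}|=C\lambda^{-q}$. Note that $K$ is locally integrable to every power below $q$. We do not need it to be smooth in case (D).

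Put $\kappa=\chi K$.

**Lemma 2.** *There are $r>q$ and $0\le g\in L^q\cap L^r$ such that, for $u\in X$ and a.e. $x\in\Omega'$,*
$$\Big|u(x)-\int\kappa^x\cdot Au\Big|\le\int g^x\,(|Au|+\varepsilon|u|).$$

*Proof.* By density and translation, take $u$ smooth and $x=0$. We have $|c_0(u)|\le\varepsilon\int\varphi|u|$. It remains to bound $u(0)-c_0(u)-\int\kappa\cdot Au$.

In case (R) this equals $\int((1-\chi)K-\varphi*K)Au$, and the kernel is $O((1+|y|)^{s-Q-1})$.

In case (D) it equals $\int K\cdot T_0u$, whose modulus is at most $C\int_{S_0}|K|\,P|Au|$. By Fubini's theorem and Young's inequality, this has the form $\int g|Au|$ with $g$ as required. ∎

We fix $r$ so close to $q$ that
$$1\le(q-1)r'<q\qquad\text{and}\qquad 1/p+1/r>1/q.$$

## 3. Peaks

Let $\mathcal D(\xi,\zeta)=|\xi|^p/p+|\zeta|^q/q-\xi\cdot\zeta\ge0$. Young's inequality gives
$$|\xi|^p\le C(\mathcal D(\xi,\zeta)+|\zeta|^q),\qquad|\zeta|^q\le C(\mathcal D(\xi,\zeta)+|\xi|^p).\tag{8}$$
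For $t\ge1$ put $k_t=\kappa1_{G\setminus B_t}$, so that $t-1\le\|k_t\|_q^q\le t$.

Throughout this section $\|u\|\le1$ and $M\ge1$. Call $(x,t)\in\Omega\times[1,\infty)$ an **$M$-peak** of $u$ if, for one choice of sign, $F=\pm t^{1/p}Au$ satisfies
$$\int\mathcal D(F,k_t^x)+\varepsilon t\|u\|_p^p\le M.$$
Put $m_u(t)=e^t\,|\{|u|^q>t\}|$.

**Lemma 3.** *For $t\ge1$ we have $m_u(t)\le C$. If $E\subset\{|u|^q>t\}$ and $|E|\ge e^{-t-M}$, then $(x,t)$ is a $CM$-peak for some $x\in E$.*

*Proof.* First let $E\subset\Omega'$ be any set of measure $e^{-\tau}$, with $\tau\ge1$. Write $\overline f$ for the average of $f^x$ over $x\in E$. Put $h_1=\overline{|K|1_{B_\tau}}$ and $h=h_1+\overline g$. By (7),
$$|\overline{k_\tau}|+h_1\le\overline{|\kappa|}\le Ce^{\tau/q},\qquad\|h_1\|_1\le Ce^{-\tau/p}.\tag{9}$$
Hence $\int\overline{|\kappa|}^{\,q-1}h_1\le C$ and $\|h\|_q\le C$. Since $\kappa\in L^{(q-1)r'}$ and $g\in L^r$, also $\int\overline{|\kappa|}^{\,q-1}\overline g\le C$. Therefore
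$$\int(|\overline{k_\tau}|+2h)^q\le\|\overline{k_\tau}\|_q^q+C\int\big(|\overline{k_\tau}|^{q-1}h+h^q\big)\le\tau+C.\tag{10}$$

Now suppose $\pm u>t^{1/q}$ on $E$. Put $F=\pm t^{1/p}Au$ and $Z=\int h|F|+\varepsilon t^{1/p}\int\overline g|u|$. Lemma 2 gives the first inequality below, and Young's inequality with (10) gives the second:
$$t\le\int F\cdot\overline{k_\tau}+Z,\qquad \int F\cdot\overline{k_\tau}+2Z\le\frac tp+\frac\tau q+C.\tag{11}$$
Thus $t\le\tau+C$. Since also $|\{|u|>1\}|\le C$, we get $m_u\le C$.

For the second assertion, shrink $E$ so that $u$ has one sign on it and $\tau=t+M+1$. Eliminating $Z$ from (11) gives $\int F\cdot\overline{k_\tau}\ge t-CM$. So $\int F\cdot k_\tau^x\ge t-CM$ for some $x\in E$, and
$$\int\mathcal D(F,k^x_\tau)+\frac{\varepsilon t}p\|u\|_p^p\le\frac tp+\frac\tau q-\int F\cdot k_\tau^x\le CM.$$
By (7) and (8), replacing $k_\tau$ by $k_t$ costs at most $CM$. ∎

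**Lemma 4.** *There is $C$ with the following property. If $(x_1,t_1)$ and $(x_2,t_2)$ are $M$-peaks of $u$ with $t_1,t_2\ge CM$, then $|t_1-t_2|\le CM$ and $x_2\in x_1B_{t_1-CM}$.*

*Proof.* We may assume $t_1\le t_2$. Define $j$ by $R_j=\max(R_{t_1},|x_1^{-1}x_2|/2)$. Put $j^+=\max(j,0)$ and $U=x_2B_{j^+}$.

The set $U\setminus x_1B_{t_1}$ lies in an annulus about $x_1$ whose radii have ratio $3$. Hence $\int_U|k_{t_1}^{x_1}|^q\le C$, and (8) gives $t_1\int_U|Au|^p\le CM$. Applying (8) to the second peak,
$$t_2-j^+\le1+\int_U|k_{t_2}^{x_2}|^q\le C_1M\,t_2/t_1.$$
If $t_1\ge2C_1M$, this gives $t_1\ge j^+\ge t_2/2$. Then $j=j^+$ and $t_2-j\le2C_1M$, which proves both claims. ∎

By Lemmas 3 and 4, the set $\{t\ge1:m_u(t)\ge e^{-M}\}$ has length at most $CM$. This is an analogue of the level-set estimate in [A]. Integrating,
$$\int_1^\infty m_u\,dt\le C,\qquad\int_1^\infty\min(m_u,e^{-M})\,dt\le Ce^{-M/2}.\tag{12}$$
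Since $0\le\Phi'(t)\le e^t$, for every measurable $U$ and every $T\ge1$ we have
$$\int_U\Phi(|u|^q)\le\int\Phi(\min(|u|^q,T))+\int_T^\infty e^t\,|U\cap\{|u|^q>t\}|\,dt.\tag{13}$$
Taking $T=1$, and using $q\ell\ge p$ in (b), we obtain $\mathsf S<\infty$.

**Lemma 5.** *Fix $M$.*

*(i) If $u$ has an $M$-peak $(x,t)$ with $t\ge C(M)$, then $\|u\|_{q\ell}\ge c(M)t^{-1/p}$.*

*(ii) If $u_k$ has an $M$-peak $(x_k,t_k)$ and $t_k\to\infty$, then $\int\Phi(\min(|u_k|^q,T))\to0$ for each $T$.*

*Proof.* (i) Take $x=0$. Let $U=B_1\setminus\overline{B_J}$ with $J=1+q(M+2)$, and let $t\ge J$. Since $F\cdot K\ge|K|^q/q-\mathcal D(F,K)$, we have $\int_UF\cdot K\ge2$. By (8), $\|F\|_{L^p(U)}\le C(M)$. Choose a field $\zeta\in C_c^\infty(U)$, depending only on $M$, sufficiently close to $K$ in $L^q(U)$. Then
$$1\le\int F\cdot\zeta\le t^{1/p}\|u\|_{q\ell}\|A^*\zeta\|_{(q\ell)'}.$$

(ii) In (b), $\|u_k\|_p^p\le M/t_k\to0$, which suffices. In (a), (8) gives $\int_{G\setminus x_kB_j}|Au_k|^p\le C(M+j)/t_k$ for every $j\ge1$. Hence $Au_k\rightharpoonup0$ in $L^p$, so $u_k\to0$ in measure on $\Omega$. ∎

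**Lemma 6.** *In (a), every $M$-peak $(x,t)$ with $t\ge C(M)$ satisfies $\operatorname{dist}(x,\partial\Omega)\ge c(M)$.*

*Proof.* Take $x=0$, and let constants depend on $M$. By (H) there is an integer $d\ge2$ such that, for large integers $J$, the inequality $\operatorname{dist}(0,\partial\Omega)<R_{J+Q}$ implies $|B_J\setminus\Omega|\ge3e^{-dJ}$.

Suppose this happens and $t\ge dJ$. Then for some integer $j\in[J,dJ]$, the set $S_j\setminus\Omega$ contains a set $E\subset\Omega'$ of measure $e^{-dj}$. As before, bars denote averages over $E$.

By (8), $\|F\|_{L^p(S_i)}\le C$ for all $i$. Also $|F|\le C|\kappa|^{q-1}+C\mathcal D(F,k_t)^{1/p}$, so $\int\overline g|F|\le C$. Since $u=0$ on $E$, Lemma 2 gives $\int F\cdot\overline\kappa\le C$. We split this integral into four parts.

* On $G\setminus B_{j-Q}$, the integral of $F\cdot\kappa$ is at least $j/q-C$. For $i<j-Q$ the norms $\|\overline\kappa-\kappa\|_{L^q(S_i)}$ are bounded, and they vanish for $i<-1$. For $i>Q$ they tend to $0$ uniformly as $j-i\to\infty$, by scaling and continuity of translation in $L^q$. So this part is at least $j/q-o(j)$.
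* On $B_{j-Q}\setminus B_{j+2Q}$, we have $\|F\|_p\le C$, and $\|\overline\kappa\|_q^q\le dj+C$ by (10). This part is $O(j^{1/q})$.
* On $B_{j+2Q}\setminus B_{dj}$, we have $\|F\|_p\le Cj^{1/p}$. Here $|z^{-1}y|$ is comparable to $R_j$ for $z\in E$, so $\|\overline\kappa\|_q\le C$ on this set. This part is $O(j^{1/p})$.
* On $B_{dj}$, we have $\|F\|_1\le Ce^{-dj/q}$, and $|\overline\kappa|\le Ce^{dj/q}$ by (9). This part is $O(1)$.

Thus $j/q-o(j)\le C$, which is impossible once $J$ is large in terms of $M$. ∎

## 4. The cost of changing scale

In case (D) with $p>2$, or with $p<2$ and $A$ degenerate, put
$$\eta_0=\frac{2p}{|p-2|}-1 .$$
In all other cases let $\eta_0$ be any number greater than $\ell/(p-1)$.

If $p>2$, then $\frac{p+2}{p-2}>\frac p{p-1}>\frac{\ell}{p-1}$. If $p<2$, then $\ell=1$, and $\frac{3p-2}{2-p}>\frac1{p-1}$ exactly when $p>4/3$. So admissibility allows us to fix $\eta$ with
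$$\frac{\ell}{p-1}<\eta<\eta_0.\tag{14}$$

**Proposition 7.** *Fix an integer $j_0\ge1$ and suppose $x\overline{B_{j_0}}\subset\Omega$. Let $\rho$ be a bounded probability density on $B_0$, and put*
$$\mathcal N(t)=\sup_{\|u\|\le1}\Big|\int(\rho_t)^x\,u\Big|^q .$$

*(i) $\mathcal N(t)\ge t-C(\rho)$ for large integers $t$.*

*(ii) Let $N$ and $L\ge8N$ be integers, and suppose $\rho\le\Lambda:=\exp(\log^3N)$. If $N$ exceeds a threshold independent of $x$, $\rho$ and $L$, then*
$$\mathcal N(7N)-7N\ \ge\ \mathcal N(L)-L-N^{-\eta}.$$

We translate so that $x=0$.

### Proof in case (R)

By the Hahn–Banach theorem, $\mathcal N(t)$ is the minimum of $\|\sigma\|_q^q+\varepsilon\|f\|_q^q$ subject to
$$\int\sigma A\psi+\varepsilon\int f\psi=\int\rho_t\psi\qquad(\psi\in C_c^\infty(\Omega)).$$
Write $\sigma=k+h$, where $k=(\rho_t-\varphi)*K\in L^q$. When $\varepsilon=0$, $\varphi$ vanishes on $\Omega$. So by (1) the constraint becomes
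$$\int hA\psi=\varepsilon\int(\varphi-f)\psi,\tag{15}$$
which involves neither $\rho$ nor $t$. Put $Z=\|h\|_q+\varepsilon\|f\|_q$ and $B=B_{j_0+2}$.

**Step 1: (15) implies $\|h\|_{L^r(B)}\le C(1+Z)$.** Let $\zeta\in C_c^\infty(B)$ and $z=\zeta*K$. For $j\le j_0$ put $z_j=(\chi_{j-1}-\chi_j)z$.

The functions $z_j\circ D_{-j}$ have a fixed compact support, and each of their derivatives is $O(e^{j/q}\|\zeta\|_1)$. Hence $\|Az_j\|_p\le Ce^{j/q}\|\zeta\|_1$. The series $A(\chi_{j_0}z)+\sum_{j\le j_0}Az_j$ therefore converges in $L^p$. Pairing it with test functions and using (1) and the symmetry of $A$ shows that its sum is $\zeta$.

Since $1/p+1/r>1/q$, Young's inequality gives $\|\chi_{j_0}z\|_p\le C\|\zeta\|_{r'}$. Applying (15) with $\psi=\chi_{j_0}z$ yields $|\int h\zeta|\le C(1+Z)\|\zeta\|_{r'}$.

**Step 2: minimizers are uniformly bounded.** For large $t$, the function $k$ is bounded in $L^{(q-1)r'}(B)$ and in $L^q(G\setminus B)$, uniformly in $\rho$ and $t$. Compare a minimizer with $(h,f)=(0,\varphi)$, using
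$$|k+h|^q-|k|^q\ge c|h|^q-C|k|^{q-1}|h|.$$
By Step 1, $Z^q\le C(1+Z)$, so $Z\le C_1$. We may therefore minimize over the fixed set $\mathcal H$ of pairs that satisfy (15) and $Z\le C_1$.

**Step 3: the energy splits.** For $(h,f)\in\mathcal H$ put $\tilde h=h-\varphi*K$ and
$$\Delta=|\rho_t*K+\tilde h|^q-|\rho_t*K|^q-|K+\tilde h|^q+|K|^q .$$
On $B_{t/2}$ we use
$$|\Delta|\le C(|\rho_t*K|+|K|)^{q-1}|\tilde h|+C|\tilde h|^q .$$
By Step 1, the right side is bounded in $L^{1+c}(B)$ for some $c>0$. Outside $B_{t/2}$, (3) gives
$$|\Delta|\le C(|y|^{s-Q}+|h|)^{q-1}R_t|y|^{s-Q-1}.$$
Hölder's inequality on each region gives $\int|\Delta|\le Ce^{-ct}$. Now
$$|\sigma|^q=\big(|\rho_t*K|^q-|K|^q1_{G\setminus B_0}\big)+\big(|K+\tilde h|^q-|K|^q1_{B_0}\big)+\Delta .$$
By scaling and (7), the first bracket has integral $t+E_{\rm in}(\rho)$, with $E_{\rm in}(\rho)$ finite. The integral of the second bracket is bounded on $\mathcal H$ and does not involve $\rho$ or $t$. Adding $\varepsilon\|f\|_q^q$ and minimizing over $\mathcal H$ gives
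$$\mathcal N(t)=t+E_{\rm in}(\rho)+E_{\rm out}+O(e^{-ct}),$$
with $E_{\rm out}$ independent of $\rho$ and $t$, and with a uniform error. Both assertions follow. ∎

### Proof in case (D)

The functional $\mathcal J_t(v)=\int\rho_tv-\|v\|^p/p$ has maximum $\mathcal N(t)/q$ on $X$. The function $\Gamma^{j_0,t-1}$ equals $t-1-j_0$ on $B_t$ and satisfies $\|\Gamma^{j_0,t-1}\|^p\le t+C$. This proves (i), with $C$ independent of $\rho$.

For (ii), let $v$ maximize $\mathcal J_L$. We show that $Av$ is close to $A\Gamma$ on the intermediate shells, and then remove most of those shells.

**Step 1: an energy bound independent of $L$.** Put
$$\mathcal E=\int\mathcal D(Av,k_L)+\frac\varepsilon p\|v\|_p^p .$$
By (8), $W(v)+|c_0(v)|\le C(1+\mathcal E)^{1/p}$. By (5), (6) and Lemma 1(iii),
$$c_L(v)-c_0(v)=\int k_L\cdot Av+O(W(v)),\qquad\Big|\int\rho_Lv-c_L(v)\Big|\le C\Lambda W(v).$$
Consequently
$$\frac Lq-C\le\mathcal J_L(v)\le\frac Lq-\mathcal E+C\Lambda(1+\mathcal E)^{1/p},$$
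so $\mathcal E\le C\Lambda^q$. Put $w=v-\Gamma$ and $b=Aw=Av-a$. Lemma 1(iii) gives
$$\varepsilon\|v\|_p^p\le C\Lambda^q,\qquad\|\chi_j(w-c_j(w))\|_p^p\le C\Lambda^qe^{-j}.\tag{16}$$

Let $H(z)=(|a|+|z|)^{p-2}|z|^2$, which depends on the point of $G$ through $a$. It is increasing and doubling in $|z|$. Put $\sigma=|Av|^{p-2}Av$. The standard inequalities for the $p$-Laplacian (see [DE]) give
$$cH(z)\le\mathcal D(a+z,K)\le CH(z),\qquad(\sigma-K)\cdot b\ge cH(b),\tag{17}$$
and $|\sigma-K|\le C(|a|+|b|)^{p-2}|b|$. Since $t\mapsto(|a|+t)^{p-2}t$ is increasing, the last bound implies
$$|\sigma-K||z|\le C\big(H(b)+H(z)\big).\tag{18}$$

Put $e_i=\int_{S_i}H(b)$ and $\tilde e_j=\sum_ie^{-\gamma|i-j|}e_i$. Both $\sup_ie_i$ and $\sum_{1\le i<L}e_i$ are at most $C\Lambda^q$. Hence
$$\sum_{0\le j\le L}\tilde e_j\le C\Lambda^q.\tag{19}$$

**Step 2: the cost of a cutoff.** We claim that
$$\int_{S_j}H(\lambda T_jw)\le C(\tilde e_j+\lambda^{1+\eta_0})\qquad(0<\lambda\le1).\tag{20}$$
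Recall that $\int_{S_j}|a|^p=1$.

*Suppose $p\ge2$.* Then $|b|^p\le H(b)$, so Lemma 1(iii) gives $\|T_jw\|_p^p\le C\tilde e_j$. By Hölder's inequality, the left side of (20) is at most $C(\tilde e_j+\lambda^2\tilde e_j^{2/p})$. This suffices for $p=2$. For $p>2$, use $\lambda^2\tilde e_j^{2/p}\le\tilde e_j+\lambda^{2p/(p-2)}$.

*Suppose $p<2$.* Write $b=b'+b''$ with $b'=b1_{\{|b|\le|a|\}}$. Then
$$\int_{S_i}\big(|a|^{p-2}|b'|^2+|b''|^p\big)\le Ce_i .$$
Hölder's inequality gives $\int_{S_i}|b|^p\le C(e_i+e_i^{p/2})$. By Lemma 1(iii) and Jensen's inequality, $\|T_jw\|_p^p\le C(\tilde e_j+\tilde e_j^{p/2})$. Now use $H(z)\le|z|^p$ and $\lambda^p\tilde e_j^{p/2}\le\tilde e_j+\lambda^{2p/(2-p)}$. This proves (20) when $A$ is degenerate.

*Suppose $p<2$ and $A$ is nondegenerate.* Then $[b']_{2,i}^2+[b'']_{p,i}^p\le Ce_i$. Scale to $j=0$. On $S_0$, Lemma 1(i) gives
$$H(T_0w)\le C(P|b'|)^2+C(P|b''|)^p .$$
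Lemma 1(ii), with exponents $2$ and $p$, bounds the integral by $C\tilde e_0$. This completes the proof of (20).

**Step 3: decay on the intermediate shells.** For $N\le j\le3N$ put $\psi_j=w^{j,L-j}\in X$. This function is constant on $B_L$, so (6) gives
$$\int\rho_L\psi_j=\int K\cdot A\psi_j.\tag{21}$$
The Euler equation of $v$, together with (16), yields
$$\Big|\int(\sigma-K)\cdot A\psi_j\Big|=\varepsilon\Big|\int|v|^{p-2}v\,\psi_j\Big|\le C\Lambda^qe^{-N/p}.$$

Let $\lambda=N^{-1}\log^4N$ and $y_j=\tilde e_j+\tilde e_{L-j}$. Expand $A\psi_j$ by (5). The factor $\chi_j-\chi_{L-j}$ is nonnegative, and equals $1$ on $S_i$ for $j<i<L-j$. Apply (17) to the main term. Apply (18), with $z=\lambda T_jw$ and $z=\lambda T_{L-j}w$, and then (20), to the other two terms. This gives
$$\sum_{j<i<L-j}e_i\le C(y_j/\lambda+\lambda^{\eta_0}).$$

Put $Y_j=\sum_{j\le i\le L-j}\tilde e_i$. Then $y_j=Y_j-Y_{j+1}$. Summing geometric series gives $Y_j\le C\sum_{j<i<L-j}e_i+Cy_j$. Hence
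$$Y_{j+1}\le(1-c\lambda)Y_j+C\lambda^{1+\eta_0}.$$
Iterating from $N$ to $2N$ and using (19),
$$Y_{2N}\le C\Lambda^qe^{-c\log^4N}+C\lambda^{\eta_0}\le C\lambda^{\eta_0}.\tag{22}$$

**Step 4: replacing $v$ by $\Gamma$ on the intermediate shells.** Put
$$v^\flat=v-\frac1N\sum_{j=2N}^{3N-1}\psi_j .$$
On $S_i$ with $3N\le i\le L-3N$, the function $v^\flat$ equals $\Gamma$ plus a fixed constant. For $2N\le j<3N$, formula (5) gives
$$Av^\flat-a=\theta b-\tfrac1NT_jw\ \text{ on }S_j,\qquad Av^\flat-a=\theta b+\tfrac1NT_{L-j}w\ \text{ on }S_{L-j},$$
where $\theta$ is a function with values in $[0,1]$. Outside $U=B_{2N}\setminus B_{L-2N+1}$ we have $Av^\flat=Av$.

Let $\mathcal J^0_t$ be $\mathcal J_t$ without the term $\varepsilon\|v\|_p^p/p$. By (21),
$$\mathcal J_L^0(v^\flat)-\mathcal J_L^0(v)=\int_U\big(\mathcal D(Av,K)-\mathcal D(Av^\flat,K)\big).$$
Discard the first term. Bound the second by (17), by (20) with $1/N$ in place of $\lambda$, and by (22). We obtain
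$$\mathcal J_L^0(v^\flat)-\mathcal J_L^0(v)\ge-C(Y_{2N}+N^{-\eta_0})\ge-C\lambda^{\eta_0}.$$

**Step 5: removing shells.** Put $d=L-7N$, and define
$$\tilde v=v^\flat\ \text{ outside }B_{3N},\qquad\tilde v=v^\flat\circ D_{-d}-d\ \text{ on }B_{3N}.$$
Since $\Gamma\circ D_{-d}=\Gamma+d$, the two formulas agree on $B_{3N}\setminus B_{4N}$. Gluing them with $\chi_{3N}$ and using Lemma 1 shows that $\tilde v\in X$.

We have removed $d$ shells, each of energy $\int_{S_i}|a|^p=1$. Hence
$$\|A\tilde v\|_p^p=\|Av^\flat\|_p^p-d,\qquad\int\rho_{7N}\tilde v=\int\rho_Lv^\flat-d,$$
so $\mathcal J^0_{7N}(\tilde v)=\mathcal J^0_L(v^\flat)-d/q$. Finally,
$$\tilde v-v=\frac1N\sum_{j=2N}^{3N-1}\Big(\big[\chi_{L-j}(w-c_{L-j}(w))\big]\circ D_{-d}-\chi_j(w-c_j(w))\Big).$$
By (16), $\varepsilon\big|\|\tilde v\|_p^p-\|v\|_p^p\big|\le C\Lambda^qe^{-N/p}$. Altogether,
$$\mathcal N(7N)\ge q\mathcal J_{7N}(\tilde v)\ge\mathcal N(L)-d-C\lambda^{\eta_0}.$$
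Since $\eta<\eta_0$, this proves (ii). ∎

## 5. Maximizing sequences do not concentrate

**Proposition 8.** *Suppose $\|u_k\|\le1$ and $\int\Phi(|u_k|^q)\to\mathsf S$. Then, for fixed $M_0$, the functions $u_k$ cannot have $M_0$-peaks $(x_k,t_k)$ with $t_k\to\infty$.*

*Proof.* Suppose they do. There is a fixed $j_0$ with $x_k\overline{B_{j_0}}\subset\Omega$ for large $k$; in (a) this is Lemma 6. Fix a large integer $N$ and put $\Theta=\log^2N$. Below, $o(1)$ refers to $k\to\infty$ with $N$ fixed, and constants do not depend on $N$.

**Step 1: localization.** Put $L=\lfloor t_k-\Theta\rfloor$ and
$$E_k=\big\{y\in x_kB_L:\ \big||u_k(y)|^q-t_k\big|\le\Theta\big\}.$$
Let $M=c\Theta$ with $c>0$ small. For large $N$ we have $M\ge M_0$. For large $k$, Lemmas 3 and 4 then give the following. If $t\ge\Theta$ and a set $E\subset\{|u_k|^q>t\}$ has $|E|\ge e^{-t-M}$, then $|t-t_k|\le\Theta/2$ and $E$ meets $x_kB_L$.

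We deduce that
$$e^t\,|\{|u_k|^q>t\}\setminus E_k|\le Ce^{-M}\qquad(t\ge\Theta).$$
This is immediate if $|t-t_k|>\Theta/2$. Otherwise the set is covered by $\{|u_k|^q>t\}\setminus x_kB_L$ and $\{|u_k|^q>t_k+\Theta\}$. These have measures at most $e^{-t-M}$ and $Ce^{-t-\Theta/2}$.

The left side is also at most $m_{u_k}(t)$. So (12), (13) and Lemma 5(ii) give
$$\int_{E_k}e^{|u_k|^q}\ge\mathsf S-Ce^{-M/2}-o(1).$$

Changing the sign of $u_k$, assume $c_L(u_k(x_k\,\cdot))\ge0$. By Lemma 1(iii),
$$|E_k\cap\{u_k<0\}|\le Ce^{-L}(t_k-\Theta)^{-1/q},$$
so this set contributes $o(1)$. Put $E_k^+=E_k\cap\{u_k>0\}$. Since $e^{-M/2}$ decays faster than any power of $N$, for large $k$ we have
$$Z_k:=\int_{E_k^+}e^{u_k^q}\ge\mathsf S-N^{-\eta}.$$

**Step 2: change of scale.** The probability density $\mu=Z_k^{-1}e^{u_k^q}1_{E_k^+}$ has the form $(\rho_L)^{x_k}$, where $\rho$ is a density on $B_0$ and $\rho\le Ce^{2\Theta}\le\Lambda$.

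On $E_k^+$ we have $u_k=(t_k+\xi)^{1/q}$ with $|\xi|\le\Theta$. Taylor expansion gives $(\int\mu u_k)^q=\int\mu u_k^q+O(\Theta^2/t_k)$. Since $\int\mu\log\mu=\int\mu u_k^q-\log Z_k$, it follows that
$$\mathcal N(L)-\int\mu\log\mu\ge\log Z_k-o(1).$$

Fix one sufficiently large $k$. Put $\tilde\mu=(\rho_{7N})^{x_k}$ and $B=x_kB_{7N}$. Then $\tilde\mu\le e^{8N}$ and
$$\int\tilde\mu\log\tilde\mu=\int\mu\log\mu-(L-7N).$$
Choose $u\in X$ with $\|u\|=1$ and $|\int\tilde\mu u|^q=\mathcal N(7N)$. By Jensen's inequality and Proposition 7(ii),
$$\int\tilde\mu|u|^q-\int\tilde\mu\log\tilde\mu\ge\log\mathsf S-CN^{-\eta}.\tag{23}$$
Jensen's inequality also gives
$$\log\int_Be^f\ge\int\tilde\mu f-\int\tilde\mu\log\tilde\mu.\tag{24}$$
Hence $\int_Be^{|u|^q}\ge\mathsf S-CN^{-\eta}$.

Any fixed polynomial in $t\ge0$ is at most $C(1+\Phi(t))^{1/2}$. By Cauchy–Schwarz, its value at $|u|^q$ has integral $O(|B|^{1/2})$ over $B$. Therefore
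$$\int_B\Phi(|u|^q)\ge\mathsf S-CN^{-\eta},\qquad\int_B|u|^{q\ell}\le Ce^{-N}.\tag{25}$$

**Step 3: the gain outside $B$.** Since $m_u\le C$,
$$\int\tilde\mu\,(|u|^q-9N)_+\le Ce^{8N}e^{-9N}.$$
Use (23) and (24) with $f=\min(|u|^q,9N)$. For large $N$,
$$\tfrac34\mathsf S\le\int_Be^f\le e^N|B|+\int_N^{9N}m_u\,dt .$$
Thus $\int_N^{9N}m_u\,dt\ge\mathsf S/2$.

By (12) there is $M_1$, independent of $N$, such that $m_u(t)\ge e^{-M_1}$ for some $t\in[N,9N]$. Lemmas 3 and 5(i) give $\|u\|_{q\ell}^{q\ell}\ge cN^{-\ell/(p-1)}$. Combining this with (25) and $\Phi(t)\ge t^\ell/\ell!$,
$$\mathsf S\ge\int\Phi(|u|^q)\ge\mathsf S-CN^{-\eta}+cN^{-\ell/(p-1)} .$$
For large $N$ this contradicts (14). ∎

## 6. Proof of the Theorem

**The sharp exponent.** Finiteness for $\alpha\le1$ was proved in §3. Let $\alpha>1$, and apply Proposition 7(i) with $\rho=1_{B_0}$. By Jensen's inequality, the supremum is at least $e^{-t}\Phi(\alpha(t-C))$, which tends to infinity with $t$.

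**Uniform integrability.** Let $(u_k)$ be a maximizing sequence for $\alpha=1$. We claim that
$$\lim_{T\to\infty}\sup_k\int_{\{|u_k|^q>T\}}e^{|u_k|^q}=0.\tag{26}$$
The integral is at most $2\int_{T-1}^\infty m_{u_k}\,dt$. If (26) fails, then along a subsequence $\int_{T_k}^\infty m_{u_k}\,dt\ge c>0$ with $T_k\to\infty$. By (12), $m_{u_k}(t_k)\ge e^{-M}$ for a fixed $M$ and some $t_k\ge T_k$. Lemma 3 then produces peaks that Proposition 8 excludes.

**Part (a).** Along a subsequence, $u_k\to u$ weakly and almost everywhere. By (26) and Vitali's theorem, $\int\Phi(|u|^q)=\mathsf S>0$. Hence $\|u\|=1$, since otherwise a multiple of $u$ would exceed $\mathsf S$. Uniform convexity gives strong convergence.

**Part (b).** It remains to exclude vanishing and splitting. This follows the usual concentration–compactness scheme of Lions; compare [I]. Put $\beta=1/\ell!$ if $p$ is an integer, and $\beta=0$ otherwise.

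*First, $\mathsf S>\beta$.* This is clear when $\beta=0$, and it is the hypothesis when $p=2$. Let $p\ge3$ be an integer, and fix $u$ with $\|Au\|_p=\|u\|_p=1$. For $0<\theta<1$, dilate $\theta^{1/p}u$ so that the $p$-th power of its $L^p$ norm is $1-\theta$. The first two terms of $\Phi$ give
$$\mathsf S\ge(1-\theta)(\beta+c\theta^{q/p}).$$
This exceeds $\beta$ for small $\theta$, because $q<p$.

Put $\Psi(z)=\Phi(|z|^q)-\beta|z|^p\ge0$ and
$$\mathcal G(u)=\int\Phi(|u|^q)-\beta\|u\|^p=\int\Psi(u)-\beta\|Au\|_p^p .$$
There is $\vartheta>0$ with $\Psi(\lambda z)\le\lambda^{p(1+\vartheta)}\Psi(z)$ for $0\le\lambda\le1$. Hence
$$\mathcal G(u)\le(\mathsf S-\beta)\|u\|^{p(1+\vartheta)}\qquad(\|u\|\le1),\tag{27}$$
while $\liminf\mathcal G(u_k)\ge\mathsf S-\beta$.

*Next, we extract profiles.* Fix $\delta>0$. By (26) and $\Psi(z)=o(|z|^p)$ at $0$, there is $\lambda>1$ such that the set where $|u_k|\notin[1/\lambda,\lambda]$ contributes at most $\delta/2$ to $\int\Psi(u_k)$. By (4), for a large fixed $t$, all but $\delta$ of this integral comes from
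$$V_k=\{|\Pi_tu_k|\ge1/(2\lambda)\}.$$
Each $x\in V_k$ satisfies $\int_{xB_0}|u_k|^p\ge c(t,\lambda)$. So $V_k$ is covered by a bounded number of balls of radius $2R_0$.

Pass to a subsequence and merge balls that stay at bounded distance. We obtain a fixed ball $B$ and finitely many sequences $x_k^i$, with diverging mutual distances, such that $V_k\subset\bigcup_ix_k^iB$. We may assume $u_k(x_k^i\,\cdot)\to U_i$ weakly and almost everywhere. Lower semicontinuity on large disjoint balls gives
$$\sum_i\|U_i\|^p\le1,\qquad\sum_i\|AU_i\|_p^p\le\liminf_k\|Au_k\|_p^p .$$
Vitali's theorem and (27) now give
$$\mathsf S-\beta-\delta\le\sum_i\mathcal G(U_i)\le(\mathsf S-\beta)\max_i\|U_i\|^{p\vartheta}.$$

*Finally, one profile has full norm.* Take $\delta$ small. After translating and passing to a subsequence, $u_k\rightharpoonup U$ with $\|U\|^p>1/2$. Repeat the argument on this sequence with arbitrarily small $\delta$. It produces profiles with norm arbitrarily close to $1$. Their centres cannot escape to infinity, since the sum of the $p$-th powers of the norms would then exceed $1$. So they are translates of $U$, and $\|U\|=1$.

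By uniform convexity, $u_k\to U$ in $X$. Convergence in $L^p$ and (26) give $\int\Phi(|U|^q)=\mathsf S$. ∎

**Remark.** For $A$ of type (R) and real functions, the threshold $\widetilde\alpha$ of [RY] equals $\alpha_A$. Indeed, let $\|Au\|_p\le1$ and $\theta^q=\alpha/\alpha_A<1$. Apply (b) with $\omega=1$ to a dilate of $\theta u$ whose $L^p$ norm is $(1-\theta^p)^{1/p}$. This gives their inequality $\int\Phi(\alpha|u|^q)\le C\|u\|_p^p$. For $\alpha>\alpha_A$, that inequality would contradict (b).

## References

[A] D. R. Adams, *A sharp inequality of J. Moser for higher order derivatives*, Ann. of Math. 128 (1988).

[B] W. Beckner, *Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality*, Ann. of Math. 138 (1993).

[BMT] Z. Balogh, J. Manfredi, J. Tyson, *Fundamental solution for the Q-Laplacian and sharp Moser–Trudinger inequality in Carnot groups*, J. Funct. Anal. 204 (2003).

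[CaL] E. Carlen, M. Loss, *Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on Sⁿ*, Geom. Funct. Anal. 2 (1992).

[CC] L. Carleson, S.-Y. A. Chang, *On the existence of an extremal function for an inequality of J. Moser*, Bull. Sci. Math. 110 (1986).

[CLZ] L. Chen, G. Lu, M. Zhu, *Existence and nonexistence of extremals for critical Adams inequalities in ℝ⁴ and Trudinger–Moser inequalities in ℝ²*, arXiv:1812.00413.

[CoL] W. Cohn, G. Lu, *Best constants for Moser–Trudinger inequalities on the Heisenberg group*, Indiana Univ. Math. J. 50 (2001).

[DE] L. Diening, F. Ettwein, *Fractional estimates for non-differentiable elliptic systems with general growth*, Forum Math. 20 (2008).

[DM] A. DelaTorre, G. Mancini, *Improved Adams-type inequalities and their extremals in dimension 2m*, arXiv:1711.00892.

[dOM] J. F. de Oliveira, A. C. Macedo, *Estimate for concentration level of the Adams functional and extremals for Adams-type inequality*, arXiv:2106.06760.

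[Fl] M. Flucher, *Extremal functions for the Trudinger–Moser inequality in 2 dimensions*, Comment. Math. Helv. 67 (1992).

[FM] L. Fontana, C. Morpurgo, *Adams inequalities on measure spaces*, arXiv:0906.5103; see also arXiv:1702.02078 and arXiv:1906.07784.

[Fo] G. B. Folland, *Subelliptic estimates and function spaces on nilpotent Lie groups*, Ark. Mat. 13 (1975).

[FR] V. Fischer, M. Ruzhansky, *Quantization on Nilpotent Lie Groups*, Birkhäuser, 2016.

[HS] W. Hebisch, A. Sikora, *A smooth subadditive homogeneous norm on a homogeneous group*, Studia Math. 96 (1990).

[I] M. Ishiwata, *Existence and nonexistence of maximizers for variational problems associated with Trudinger–Moser type inequalities in ℝᴺ*, Math. Ann. 351 (2011).

[KLMS] S. Kumar, N. Lam, D. K. Mahanta, A. Sarkar, *Sharp constants and maximizers for weighted Moser–Trudinger inequalities on the Heisenberg group*, arXiv:2611.10900.

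[Li] K.-C. Lin, *Extremal functions for Moser's inequality*, Trans. Amer. Math. Soc. 348 (1996).

[LL] N. Lam, G. Lu, *Sharp Moser–Trudinger inequality on the Heisenberg group at the critical case and applications*, Adv. Math. 231 (2012).

[LR] Y. Li, B. Ruf, *A sharp Trudinger–Moser type inequality for unbounded domains in ℝⁿ*, Indiana Univ. Math. J. 57 (2008).

[LS] J. Li, W. Sun, *A dual variational principle for the Moser–Trudinger inequality: existence, uniqueness and stability of extremals*, arXiv:2610.25375.

[LY] G. Lu, Y. Yang, *Adams' inequalities for bi-Laplacian and extremal functions in dimension four*, Adv. Math. 220 (2009).

[Ma] L. Martinazzi, *Fractional Adams–Moser–Trudinger type inequalities*, arXiv:1506.00489.

[MM] G. Mancini, L. Martinazzi, *Extremals for fractional Moser–Trudinger inequalities in dimension 1 via harmonic extensions and commutator estimates*, Adv. Nonlinear Stud. 20 (2020).

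[Mo] J. Moser, *A sharp form of an inequality by N. Trudinger*, Indiana Univ. Math. J. 20 (1971).

[MOR] A. C. Macedo, J. F. de Oliveira, F. S. Rocha, *Adams–Trudinger–Moser inequalities of Adimurthi–Druet type regulated by the vanishing phenomenon and its extremals*, arXiv:2505.24297.

[R] B. Ruf, *A sharp Trudinger–Moser type inequality for unbounded domains in ℝ²*, J. Funct. Anal. 219 (2005).

[RY] M. Ruzhansky, N. Yessirkegenov, *Critical Gagliardo–Nirenberg, Trudinger, Brezis–Gallouet–Wainger inequalities on graded groups and ground states*, arXiv:1709.08263.

[SS] I. Shafrir, D. Spector, *Best constants for two families of higher order critical Sobolev embeddings*, Nonlinear Anal. 177 (2018).

[WZ] X. Wang, M. Zhu, *Improved singular Adams-type inequalities and the existence of extremals in dimension four*, arXiv:2611.28866.
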